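\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\RR}{\mathbf{R}_{>0}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\rig}{\mathrm{r}}
\newcommand{\am}{\mathrm{a}}
\newcommand{\oo}{\mathtt{o}}
\newcommand{\ta}{\mathtt{t}}
\newcommand{\BS}{\mathrm{BS}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\dist}{dist}

\title[Measure equivalence of generalized Baumslag--Solitar groups]{The measure equivalence classification of generalized Baumslag--Solitar groups of arbitrary rank}
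\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the generalized Baumslag--Solitar groups of all ranks up to measure equivalence, extending the rank $1$ classification of Gaboriau, Poulin, Tserunyan, Tucker-Drob and Wr\'obel. For the nonamenable groups, a complete invariant consists of two dichotomies and the closure of a reduced holonomy, taken up to measure equivalence inside an ambient Lie group.

The groups with the Haagerup property form exactly three classes, whatever their rank. In contrast, two groups $\Z^2\rtimes F$, with $F\leq\SL_2(\Z)$ finitely generated, free and nonabelian, are measure equivalent only if they are abstractly commensurable. The rigidity comes from a linearization theorem for cocycles that needs no integrability assumption.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \textbf{generalized Baumslag--Solitar group} (\textbf{GBS group}) of rank $n\geq1$ is the fundamental group $\Gamma$ of a finite graph of groups whose vertex and edge groups are isomorphic to $\Z^n$. The vertex stabilizers in the Bass--Serre tree are commensurable, so they span a common real vector space $A\cong\R^n$, on which conjugation defines the \textbf{holonomy} $\rho:\Gamma\to\GL(A)$. Whyte \cite{Why} classified these groups up to quasi-isometry in terms of $\rho$. For measure equivalence, Gaboriau, Poulin, Tserunyan, Tucker-Drob and Wr\'obel \cite{GPTTW} recently settled the case $n=1$: there are three classes, those of $\Z$, $\mathbf F_2\times\Z$ and $\BS(2,3)$.

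This article treats all ranks. Two opposite phenomena appear. The first is that the three classes from rank $1$ contain every GBS group with the Haagerup property. By \cite[Theorem 1.6]{CV}, these are the groups for which the closure of $\rho(\Gamma)$ is amenable.

\begin{theorem}\label{thm:haagerup}
A GBS group of any rank with the Haagerup property is measure equivalent to $\Z$ if it is amenable, to $\mathbf F_2\times\Z$ if it is nonamenable and $|\det\rho|\equiv1$, and to $\BS(2,3)$ in all other cases.
\end{theorem}

The second is that the remaining groups can be very rigid.

\begin{theorem}\label{thm:rigid}\leavevmode
\begin{enumerate}[(a)]
\item The groups $\Z^n\rtimes\SL_2(\Z)$, $n\geq2$, given by the action on binary forms of degree $n-1$, are pairwise not measure equivalent.
\item Let $F,F'\leq\SL_2(\Z)$ be finitely generated nonabelian free groups. Then $\Z^2\rtimes F$ and $\Z^2\rtimes F'$ are measure equivalent if and only if $F$ is commensurable with a $\GL_2(\Q)$-conjugate of $F'$, in which case they are abstractly commensurable. In particular, rank $2$ already contains infinitely many classes.
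\end{enumerate}
\end{theorem}

\subsection{Measure equivalence classification}
A \textbf{module} is a finite-dimensional real representation. We call it \textbf{amenable} if the closure of the image of the group is amenable. This property passes to submodules, quotients and extensions. Hence $A$ has a largest amenable submodule $A_\am$, and a smallest submodule $A_\rig$ with amenable quotient. Let
\[
j_A:A_\rig\longrightarrow A/A_\am
\]
be the natural map. An isomorphism between two linear maps is a pair of linear isomorphisms, of their sources and of their targets, intertwining them. The \textbf{reduced holonomy} of $\Gamma$ is
\[
\bar\rho:\Gamma\to\Aut(j_A)\times\RR,\qquad
\bar\rho(\gamma)=\bigl(\rho(\gamma)|_{A_\rig},\ \rho(\gamma)|_{A/A_\am},\ |\det\rho(\gamma)|\bigr),
\]
and $L_\Gamma$ denotes the closure of its image. Adapting a term of Whyte, we call $\Gamma$ \textbf{folded} if $\ker\bar\rho$ is nonamenable.

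Two closed subgroups $L,L'$ of a Lie group $M$ are \textbf{coupled in $M$} if $M$ carries a probability measure which is quasi-invariant under left translation by $L$ and right translation by $L'$, and whose images in $M/L'$ and $L\backslash M$ are equivalent to an $L$-invariant and an $L'$-invariant probability measure, respectively. For example, two lattices in the same closed subgroup of $M$ are coupled in $M$.

\begin{theorem}[ME classification of GBS groups]\label{thm:main}
Let $\Gamma$ and $\Lambda$ be nonamenable GBS groups, of possibly different ranks, with holonomy modules $A$ and $B$. They are measure equivalent if and only if the following three conditions hold.
\begin{enumerate}[(1)]
\item $A_\am\subseteq A_\rig$ if and only if $B_\am\subseteq B_\rig$.
\item $\Gamma$ is folded if and only if $\Lambda$ is folded.
\item The linear maps $j_A$ and $j_B$ are isomorphic and, once they are identified, $L_\Gamma$ and $L_\Lambda$ are coupled in $\Aut(j_A)\times\RR$.
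\end{enumerate}
\end{theorem}

The choice of identification in (3) is irrelevant, since the measure can be translated. The amenable GBS groups form one further class by \cite{OW}. If $A$ is irreducible and nonamenable, then $j_A$ is the identity of $A$; the theorem then says that measure equivalence remembers exactly the rank, foldedness, and the closure of $\rho(\Gamma)$ up to coupling in $\GL_n(\R)$.

\subsection{Related results}
In Whyte's theorem \cite{Why}, the role of (3) is played by the condition that the holonomy groups be, after conjugation, at finite Hausdorff distance. Both theorems reduce the classification to a relation between subgroups of a Lie group, and we do not attempt to list the classes of this relation in general. The two classifications differ: Carette \cite{Car} found quasi-isometric GBS groups only one of which has the Haagerup property.

In rank $1$, Kida \cite{Kid} showed that couplings respect the vertex groups and the modular homomorphism, which separates $\mathbf F_2\times\Z$ from $\BS(2,3)$. The couplings between nonunimodular examples are due to \cite{GPTTW}. Our proof recovers this rank $1$ classification without using it, but it owes three ideas to that article: lifting couplings to semidirect products \cite[\S3]{GPTTW}, recovering actions of tree automorphism groups from homogeneous treeings \cite[\S4]{GPTTW}, and producing such treeings by edge sliding \cite[\S8]{GPTTW}. The last builds on \cite{Gab} and on the type III sliding of Poulin \cite{Pou}. The classification of treeable locally compact groups in \cite{GPTTW} is not addressed here.

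\subsection{Outline of the proof of Theorem \ref{thm:main}}
The group $\Gamma$ is a lattice in $G\ltimes A$, where $G$ is a closed group of tree automorphisms. Likewise $\Lambda$ is a lattice in $H\ltimes B$.

\subsubsection*{Sufficiency}
In Section \ref{sec:lift} we show that the information discarded in passing from $\rho$ to $\bar\rho$ does not affect the measure equivalence class, apart from condition (1). It is then enough to couple $G$ and $H$ compatibly with the reduced holonomies. For groups that are not folded, the measure in (3) is itself such a coupling. For folded groups we build one in Section \ref{sec:slide}. A hyperbolic element of $\ker\bar\rho$ lets us replace each quotient graph by a rose. We then form a single measured graph containing rails for both roses, and slide either set of rails along the other.

\subsubsection*{Necessity}
A coupling gives a cocycle from an action of $A$ to $B$ whose cohomology class is invariant under the holonomies. In Section \ref{sec:linear} we show that it is cohomologous to a linear map on $A_\rig$, and also modulo $B_\am$. The heart of the argument is the irreducible case. A random walk on $\Lambda$ provides many directions in $A$ that the cocycle sends, at large scales, into pairwise transverse subspaces of $B$. Parallelograms then go to approximate parallelograms, so the cocycle has an approximate slope. Relative property (T) prevents this slope from being random. In Section \ref{sec:proof} we read off (1)--(3) from the resulting linear maps.

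\section{Preliminaries}

Groups are locally compact and second countable, measure spaces are standard, and maps are measurable. We discard invariant null sets freely, and make almost everywhere equivariant maps strictly equivariant as in \cite[Appendix B]{Zim}. We write pmp for probability measure preserving.

\subsection{Couplings over a Lie group}
A \textbf{coupling} of $G$ and $H$ is a space $\Omega$ with a measure class and commuting free nonsingular actions, of $G$ on the left and $H$ on the right, such that $\Omega/H$ and $G\backslash\Omega$ are standard and carry invariant probability measures in the quotient classes. Groups admitting a coupling are \textbf{measure equivalent}. This is an equivalence relation, it agrees with the usual measure preserving notion for unimodular groups, and a lattice is measure equivalent to its ambient group; see \cite{KKR} and \cite[\S2.5]{GPTTW}.

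Given continuous homomorphisms $\rho:G\to M$ and $\rho':H\to M$ to a Lie group, we say that $G$ and $H$ are \textbf{coupled over $M$} if some coupling admits a map $\Psi:\Omega\to M$ with $\Psi(gwh)=\rho(g)\Psi(w)\rho'(h)$.

\begin{lemma}\label{lem:closures}
If $G$ and $H$ are coupled over $M$, then the closures $L,L'$ of their images are coupled in $M$. Being coupled in $M$ is unaffected by passing to closed finite index subgroups, and the measure witnessing it can be taken $L\times L'$-ergodic.
\end{lemma}

\begin{proof}
Push a probability measure in the class of $\Omega$ forward by $\Psi$. Its image in $M/L'$ is equivalent to the image of the invariant measure on $\Omega/H$, which is $L$-invariant by continuity. The same holds on the other side. Convolving on the left and right with probability measures in the Haar classes of $L$ and $L'$ gives quasi-invariance and keeps both quotient classes.

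Invariant measures lift to finite covers, so the same measure works for finite index subgroups. In the other direction, average it over coset representatives on both sides. Finally, the invariant sets in $M$, $M/L'$ and $L\backslash M$ form the same algebra, over which we may disintegrate.
\end{proof}

Let $\G$ be a nonsingular discrete measured groupoid on $X$. An arrow $\pi$ goes from $\oo\pi$ to $\ta\pi$, and arrows compose as paths do. A cocycle $\sigma:\G\to G$ \textbf{models} $G$ if the action $(g,\oo\pi)\mapsto(g\sigma(\pi),\ta\pi)$ of $\G$ on $G\times X$ is free with a Borel transversal, and the quotient has a $G$-invariant probability measure in its natural class. This property is unaffected by restriction to a complete section.

\begin{lemma}\label{lem:models}
Suppose that $\sigma:\G\to G$ and $\tau:\G\to H$ model $G$ and $H$, and that $\Psi:X\to M$ satisfies $\rho(\sigma\pi)\Psi(\ta\pi)=\Psi(\oo\pi)\rho'(\tau\pi)$. Then $G$ and $H$ are coupled over $M$.
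\end{lemma}

\begin{proof}
Let $\Omega$ be the quotient of $G\times X\times H$ by $(g,\oo\pi,h)\sim(g\sigma(\pi),\ta\pi,\tau(\pi)^{-1}h)$. If $D\subseteq G\times X$ is a transversal, then $\Omega\cong D\times H$, and symmetrically. So $\Omega$ is a coupling. The map $\rho(g)\Psi(x)\rho'(h)$ descends to it.
\end{proof}

\subsection{Modules}
A module is \textbf{conformal} if the group acts by similarities of some Euclidean norm. Conformal modules are amenable. The submodules $A_\am,A_\rig$ do not change on passing to a finite index subgroup, and by Lemma \ref{lem:closures} neither do conditions (1)--(3). We therefore assume from now on that \emph{the holonomy groups of $\Gamma$ and $\Lambda$ have Zariski connected closure}. All $\Gamma$-modules and $\Lambda$-modules below are assumed to have this property, which is inherited by subquotients, duals and powers.

\begin{lemma}\label{lem:furst}
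If the projective space $\PP(A)$ has an invariant probability measure, then $A$ has a nonzero conformal submodule. In particular, the composition factors of an amenable module are conformal.
\end{lemma}

\begin{proof}
Among the subspaces of least dimension having positive measure, finitely many have maximal measure. By connectedness each of them is invariant. On such a subspace the measure vanishes on all proper subspaces, so the projective action is relatively compact by Furstenberg's lemma \cite[\S3.2]{Zim}.
\end{proof}

The next lemma is Burger's argument for relative property (T) \cite{Bur}.

\begin{lemma}\label{lem:gap}
Let $A$ be a $\Gamma$-module without nonzero amenable quotients, and fix a finite generating set of $\Gamma$. There is a constant $K$ with the following property. If $A$ acts unitarily on a Hilbert space, and each generator $\gamma$ is assigned a unitary $U_\gamma$ with $U_\gamma aU_\gamma^{-1}=\rho(\gamma)a$ for all $a\in A$, then every vector $v$ is within $K\max_\gamma\|U_\gamma v-v\|$ of an $A$-invariant vector.
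\end{lemma}

\begin{proof}
Otherwise there are asymptotically invariant unit vectors orthogonal to the $A$-invariant vectors. Their spectral measures on $A^*\smallsetminus\{0\}$ are asymptotically $\Gamma$-invariant in norm. A limit of their images in $\PP(A^*)$ contradicts Lemma \ref{lem:furst}.
\end{proof}

Let $\xi=(\xi_1,\xi_2,\dots)$ be independent uniform elements of a finite symmetric generating set of $\Lambda$, and put $\xi^+=(\xi_2,\xi_3,\dots)$.

\begin{theorem}[Furstenberg, Guivarc'h--Raugi, Goldsheid--Margulis]\label{thm:walk}
Let $B$ be an irreducible nonconformal $\Lambda$-module. There is a random subspace $h(\xi)\subseteq B$ such that:
\begin{enumerate}[(a)]
\item every family of probability measures on $\PP(B)$ with $\kappa_\xi=\xi_1\kappa_{\xi^+}$ is almost surely carried by $\PP(h(\xi))$;
\item $h(\xi)\cap h(\xi')=0$ almost surely, for independent $\xi,\xi'$.
\end{enumerate}
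\end{theorem}

Here is how this follows from the results in \cite[Chapters 4 and 10]{BQ}. The Zariski closure is reductive, and the walk has a limit point in its flag variety, whose law vanishes on proper subvarieties. Let $h(\xi)$ be the highest restricted weight space attached to this flag. It is the image of every limit point of the normalized products $\xi_1\cdots\xi_n$. The stationary measure $\kappa=\int\kappa_\xi\,d\xi$ vanishes on proper subspaces, and $\kappa_\xi=\lim\xi_1\cdots\xi_n\kappa$ by martingale convergence. This gives (a). Independent flags are opposite, so $h(\xi)$ and $h(\xi')$ are the highest and lowest weight spaces of one split torus. These weights differ because $B$ is not conformal, which gives (b).

\subsection{GBS groups as lattices}
Let $T$ be the Bass--Serre tree of $\Gamma$, which we take minimal. Put $Y=\Gamma\backslash T$, and let $G$ be the group of automorphisms of $T$ that commute with $T\to Y$. The holonomy kills the vertex groups, so it factors through the free group $\pi_1(Y)$ and extends continuously to $G$.

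Cornulier and Valette \cite[\S4]{CV} construct an embedding $\Gamma\to G\ltimes A$ that lifts $\Gamma\to G$ and sends a vertex group $\Gamma_v$ to a cocompact lattice of the open subgroup $G_v\times A$. As $\Gamma$ is transitive on $G/G_v$, it is a cocompact lattice in $G\ltimes A$. Hence this group is unimodular, and $|\det\rho|$ is the modular function of $G$. Our convention is that right translation by $g$ multiplies left Haar measure by the modular function of $g$. We write $T'$, $H$, $\rho'$ for the objects attached to $\Lambda$.

\begin{lemma}\label{lem:folded}
Let $\Gamma$ be nonamenable. If $\Gamma$ is folded, then $\ker\bar\rho$ contains an element that is hyperbolic on $T$. If not, then $G$ is a discrete free group and $\bar\rho$ maps it isomorphically onto a discrete subgroup.
\end{lemma}

\begin{proof}
A subgroup without hyperbolic elements is abelian, because each of its finitely generated subgroups fixes a vertex. This proves the first assertion.

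Suppose that $\ker\bar\rho$ is amenable. The action on $T$ is minimal and preserves no vertex, end or line, so an amenable normal subgroup acts trivially. Thus every vertex group equals $\ker\bar\rho$, and $G=\Gamma/\ker\bar\rho$ is free and nonabelian. The group $\rho(G)$ preserves a lattice of $A$, so it is discrete.

Let $P\leq\GL(A)$ consist of the maps that preserve $A_\rig$, $A_\am$ and a fixed composition series of $A_\am/(A_\am\cap A_\rig)$, and act by similarities on its factors. The kernel of the surjection $P\to\Aut(j_A)$ has a cocompact connected solvable subgroup $R$, normal in $P$: its elements act by positive scalars on these factors. By Auslander's theorem \cite[Theorem 8.24]{Rag}, the closure in $P/R$ of the image of a discrete subgroup has solvable identity component. Since $G$ embeds in $P/R$ and has no nontrivial solvable normal subgroup, it is discrete there. As $P/R\to\Aut(j_A)$ is proper, $\bar\rho(G)$ is discrete.
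\end{proof}

\section{Lifting couplings and absorbing amenable directions}\label{sec:lift}

Let a group $P$ act linearly on $A$ and $A'$. A coupling $\Sigma$ of the additive groups $A$ and $A'$ is \textbf{$P$-equivariant} if it carries a nonsingular $P$-action that satisfies $p(a\cdot s\cdot a')=(pa)\cdot(ps)\cdot(pa')$ and preserves the probability measures on both quotients. The following is a twisted form of the lifting lemma of \cite[\S3]{GPTTW}.

\begin{lemma}\label{lem:lift}
Let $C$ be a closed normal subgroup of a closed group $M^\circ\leq\GL(A')$. Let $\rho:G\to M^\circ$ and $\rho':H\to M^\circ$ be homomorphisms for which $G$ and $H$ are coupled over $M^\circ/C$. Let $A$ be a $G$-module, with $C$ acting trivially. If $A$ and $A'$ have a $(C\rtimes G)$-equivariant coupling $\Sigma$, then $G\ltimes A$ and $H\ltimes A'$ are measure equivalent.
\end{lemma}

\begin{proof}
Let $\Psi:\Omega\to M^\circ/C$ be given. Consider the triples $(w,\psi,s)$ with $w\in\Omega$, $s\in\Sigma$, and $\psi\in M^\circ$ a lift of $\Psi(w)$. Put $c(w,\psi,s)=(w,c\psi,cs)$ for $c\in C$, and
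\begin{align*}
g(w,\psi,s)&=(gw,\rho(g)\psi,gs),& a(w,\psi,s)&=(w,\psi,a\cdot s),\\
(w,\psi,s)h&=(wh,\psi\rho'(h),s),& (w,\psi,s)a'&=(w,\psi,s\cdot\psi a').
\end{align*}
These formulas define commuting actions of $G\ltimes A$ and $H\ltimes A'$, which descend to the quotient by $C$. A Borel section of $M^\circ\to M^\circ/C$ identifies this quotient with $\Omega\times\Sigma$, to which we give the product class. Both actions are free. Their orbit spaces are bundles over $G\backslash\Omega$ and $\Omega/H$, with fibers $A\backslash\Sigma$ and $\Sigma/A'$. In each case the other group preserves the measure on the base and acts by measure preserving maps between fibers.
\end{proof}

\subsection{Two equivariant couplings}
For subspaces $U\subseteq V\subseteq A$, call $C=1+\Hom(A/V,U)$ the group of \textbf{$(U,V)$-shears}. It is normal in the stabilizer of $U$ and $V$.

\begin{lemma}\label{lem:shear}
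Let $U\subseteq V\subseteq A$ be $G$-modules with $U$ and $A/V$ amenable. Then $A$ has a $(C\rtimes G)$-equivariant coupling with itself, where $C$ acts trivially on the first copy and by shears on the second.
\end{lemma}

\begin{proof}
Put $Q=A/V$ and let $L$ be the closure of $G$ in $\GL(U)\times\GL(Q)$. The group $S=(C\rtimes L)\ltimes(U\oplus Q)$ is amenable, and $U$ is normal in it. Take a free pmp action of $S/U$ on a space $X$. Its orbit relation restricts to a hyperfinite relation on a cross-section \cite{Kec92,CFW}. Therefore the tautological cocycle into $S/U$ lifts to a cocycle $\lambda$ into $S$: lift it arbitrarily along a treeing of that relation and along a retraction onto the cross-section. The formula $s(x,u)=(sx,su\lambda(s,x)^{-1})$ defines an action of $S$ on $N=X\times U$, in which $U$ translates the second coordinate.

Let $\Sigma\cong A\times X$ be the quotient of $A\times N$ by $(a+u,n)\sim(a,un)$. Writing $\bar a$ for the image of $a$ in $Q\leq S$, put
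\[
a_0\cdot[a,n]\cdot a_1=[a_0+a+a_1,\bar a_1n],\qquad g[a,n]=[ga,gn],\qquad c[a,n]=[a,cn].
\]
For $c=1+z$ we have $c\bar a_1c^{-1}=z(\bar a_1)\bar a_1$ in $S$, which gives the required equivariance. Both actions of $A$ are free. If $x\in X$ is the image of $n$, their quotient maps are $[a,n]\mapsto x$ and $[a,n]\mapsto\bar a^{-1}x$. On either quotient, all the remaining groups act through $S/U$, so they preserve the measure.
\end{proof}

We use the following theorem of Bezuglyi and Golodets \cite{BG}; see \cite[Theorem 2.4]{Mas}. Consider two outer actions of a countable amenable group on ergodic hyperfinite equivalence relations of type $\mathrm{II}_\infty$, which scale the invariant measures by the same character. Then some isomorphism of the relations intertwines the actions modulo the full group.

\begin{lemma}\label{lem:conformal}
Let $U=U_1\oplus\dots\oplus U_r$ be a sum of $r\geq1$ nonzero Euclidean spaces, and let $P$ be the product of their similarity groups, acting on $\R$ by $|\det|$. Then $U$ and $\R$ have a $P$-equivariant coupling.
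\end{lemma}

\begin{proof}
Let $P_0=(2^\Z)^r$, a cocompact lattice in $P$. Take a free pmp action of $P_0\ltimes U$ in which $U$ is ergodic, and a cross-section $Z$ for $U$. The restriction $R$ of the whole orbit relation to $Z$ is hyperfinite, and its tautological cocycle models $P_0\ltimes U$. Let $\alpha:R\to P_0$ be the projection of this cocycle. Its kernel is ergodic and pmp, it takes all values on each class, and the Radon--Nikodym cocycle of $R$ is given by $|\det\alpha|$. The skew product on $Z\times P_0$ is thus ergodic and hyperfinite of type $\mathrm{II}_\infty$. Translations define an outer action of $P_0$ on it, whose scaling character is determined by $|\det|$.

Construct $(Z',R',\alpha')$ in the same way from $P_0\ltimes\R$. The theorem just quoted gives an isomorphism $Z\times P_0\to Z'\times P_0$. Restrict it to a non-null part of $Z\times\{1\}$ that is sent into a single level. This yields an isomorphism between restrictions of $R$ and $R'$ that carries $\alpha$ to $\alpha'$. By Lemma \ref{lem:models}, $P_0\ltimes U$ and $P_0\ltimes\R$ are coupled over $P_0$. The fiber $\Sigma_0=\Psi^{-1}(1)$, with $P_0$ acting by $w\mapsto pwp^{-1}$, is a $P_0$-equivariant coupling of $U$ and $\R$. Finally, take $P\times_{P_0}\Sigma_0$, with $u\cdot[p,s]\cdot t=[p,p^{-1}u\cdot s\cdot p^{-1}t]$.
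\end{proof}

\subsection{Reduction to the reduced holonomy}
Put $A_1=A_\rig\cap A_\am$ and choose complements so that
\[
A_\rig=A_1\oplus A_2,\qquad A_\am=A_1\oplus A_0,\qquad A=A_1\oplus A_2\oplus A_0\oplus A_3.
\]
Thus $A_1,A_2,A_3$ are the kernel, image and cokernel of $j_A$, and $A_0=0$ exactly when $A_\am\subseteq A_\rig$. Write $M=\Aut(j_A)\times\RR$.

If $A_0=0$, let $A^\circ=A_1\oplus A_2\oplus A_3$ and let $M^\circ$ be its block upper triangular group. If $A_0\neq0$, add a summand $\R$ to $A^\circ$ and a factor $\RR$ to $M^\circ$. Let $C=1+\Hom(A_3,A_1)$. In the first case $M^\circ/C=\Aut(j_A)$. In the second case $M^\circ/C=M$, the last coordinate being $|\det|$. So $M^\circ/C$ is always a quotient of $M$.

If a homomorphism $G_1\to M$ factors through a discrete free group, we can lift it to $M^\circ$. We write $G_1^\circ=G_1\ltimes A^\circ$ for any such lift.

\begin{proposition}\label{prop:reduce}\leavevmode
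\begin{enumerate}[(a)]
\item If two such groups $G_1,G_2$ are coupled over $M$, and $A_1,A_3$ are amenable $G_1$-modules, then $G_1^\circ$ and $G_2^\circ$ are measure equivalent.
\item $\Gamma$ is measure equivalent to $G^\circ$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) combines Lemmas \ref{lem:lift} and \ref{lem:shear}.

For (b), apply the same lemmas to the trivial coupling $\Omega=G$. They show that we may multiply the holonomies of free generators of $\pi_1(Y)$ by arbitrary $(U,V)$-shears without changing the class of $G\ltimes A$, provided that $U\subseteq V$ are submodules with $U$ and $A/V$ amenable. With $(U,V)=(A_\am,A_\rig+A_\am)$ we erase the block $A_3\to A_0$. With $(U,V)=(A_1,A_\rig)$ we erase the block $A_0\to A_1$. Now $A$ is the direct sum of the modules $A_1\oplus A_2\oplus A_3$ and $A_0$. Further shears split off the composition factors of $A_0$ one at a time. These factors are conformal. If $A_0\neq0$, take the coupling $\Sigma$ of Lemma \ref{lem:conformal} and apply Lemma \ref{lem:lift}, with trivial $C$, to $(A_1\oplus A_2\oplus A_3)\times\Sigma$. This replaces $A_0$ by $\R$. None of these steps changes $\bar\rho$.
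\end{proof}

\section{Edge sliding into a rose}\label{sec:slide}

In this section $M$ is a Lie group with a continuous homomorphism $\delta:M\to\RR$.

\subsection{Labelled graphs and their measured covers}
A \textbf{labelled graph} is a finite connected graph $Y$ in which every oriented edge $e$ has an integer index $i(e)\geq1$ and a label $\ell(e)\in M$, with $\ell(\bar e)=\ell(e)^{-1}$ and $\ell=1$ on a spanning tree. Let $T_Y\to Y$ be the tree in which each vertex above $\oo e$ has $i(e)$ outgoing edges above $e$. Let $G_Y$ be its group of automorphisms over $Y$. Fix a lift $v\mapsto\tilde v$ of the spanning tree. Multiplying the labels along the path from $\tilde v$ to $g\tilde v$ defines a homomorphism $\rho_Y:G_Y\to M$. We require that $\delta\circ\rho_Y$ be the modular function of $G_Y$.

A \textbf{rose} is a labelled graph with one vertex. We describe a loop $e$ by the triple $(q,p,s)=(i(e),i(\bar e),\ell(e))$, and the requirement becomes $\delta(s)=q/p$. Given a finite list $S$ of such triples, let $Y(S)$ be the rose with these loops and a loop $(1,1,1)$. Let $Y(S,k)$ be obtained by adding a further loop $(k,k,1)$.

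A \textbf{measured graph} is a locally countable Borel graph on a finite measure space $(X,\mu)$, with labels in a countable subgroup of $M$, such that
\begin{equation}\label{eq:mass}
\mu(\oo E)=\delta(s)\,\mu(\ta E)
\end{equation}
whenever $\oo$ and $\ta$ are injective on a set $E$ of edges labelled $s$. Loops and multiple edges are allowed. The \textbf{mass} of a set $E$ of oriented edges is $|E|=\int\#\{e\in E:\oo e=x\}\,d\mu(x)$. Reduced paths form a groupoid $\G$, and the labels extend to a cocycle $\ell$ on $\G$. The graph \textbf{covers} $Y$ if it has a label preserving map to $Y$ for which each vertex above $\oo e$ has $i(e)$ outgoing edges above $e$.

\begin{lemma}\label{lem:cover}
If a measured graph covers $Y$, then there is a cocycle $\sigma:\G\to G_Y$ that models $G_Y$ and satisfies $\rho_Y\circ\sigma=\ell$.
\end{lemma}

\begin{proof}
For $x$ above $v$, choose measurably an isomorphism $\varphi_x$ over $Y$ from the universal cover based at $x$ to $(T_Y,\tilde v)$. A path $\pi$ from $x$ to $y$ identifies the two universal covers; put $\sigma(\pi)=\varphi_x\pi\varphi_y^{-1}$. Fix a vertex $v$, with fiber $X_v$, and let $K$ be the stabilizer of $\tilde v$. The map $\pi\mapsto\sigma(\pi)K$ is a bijection from the paths joining $x$ to $X_v$ onto $G_Y/K$. So $\G$ acts freely on $G_Y\times X$, with transversal $K\times X_v$ of finite measure. By \eqref{eq:mass} it preserves the product of left Haar measure and $\mu$.
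\end{proof}

We use two standard moves. To \textbf{slide} an edge $e$ along a subgraph not containing it is to replace it by $\pi_1e\pi_2$, where $\pi_1,\pi_2$ are paths in that subgraph. This does not change $(\G,\ell)$. To \textbf{collapse} onto a complete section $X_0$, choose a spanning forest with exactly one point of $X_0$ in each component, slide the ends of all other edges to $X_0$, and delete the forest. This replaces $\G$ by $\G|_{X_0}$.

The paths for our slides come from Hopf's equivalence theorem \cite{Hop}, which we use in two forms. Call two sets equivalent under a countable nonsingular equivalence relation if a bijection between them has its graph in the relation.
\begin{enumerate}[(H1)]
\item If the measure is preserved, two sets of finite measure are equivalent whenever they have equal measure inside every invariant set.
\item If the relation is ergodic and preserves no equivalent $\sigma$-finite measure, all non-null sets are equivalent.
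\end{enumerate}
We apply these to the amplification on $X\times\N$, in which a set of edges embeds through either its origins or its termini.

\begin{lemma}\label{lem:slide}
Let a measured graph on $X$ consist of a subgraph covering $Y(S)$, called the rails, and a non-null set $E$ of further oriented edges. Assume that:
\begin{enumerate}[(i)]
\item all labels lie in the group $\Delta$ generated by the labels of $S$;
\item the rails are ergodic;
\item every set invariant under the rail paths of label $1$ is invariant under all paths of label $1$.
\end{enumerate}
Let $k\geq1$ be an integer. If $\delta|_\Delta\equiv1$, assume also that $|E|=k\mu(X)$. Then $E$ can be slid along the rails so that the graph covers $Y(S,k)$.
\end{lemma}

\begin{proof}
If $\delta|_\Delta\not\equiv1$, the rails preserve no equivalent measure $f\mu$. Otherwise $\delta(\rho_{Y(S)}g)^{-1}f(x)$ would descend to the pmp $G_{Y(S)}$-space of Lemma \ref{lem:cover}, contradicting Poincar\'e recurrence. So in all cases (H1) or (H2) lets us slide the origins until each vertex has $k$ outgoing edges in $E$.

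Every element of $\Delta$ labels a rail path from every vertex. We can thus slide the termini until all edges of $E$ have label $1$. By \eqref{eq:mass} and (iii), in each set invariant under rail paths of label $1$, the average number of incoming edges of $E$ is now $k$. By (H1) we can slide the termini along such paths until this number is $k$ everywhere.
\end{proof}

\subsection{From folded graphs to roses}

\begin{proposition}\label{prop:rose}
Suppose that $G_Y$ is nonamenable and that $\ker\rho_Y$ contains a hyperbolic element. There is a list $S$, whose labels generate a finite index subgroup of $\Delta=\rho_Y(G_Y)$, such that $G_Y$ and $G_{Y(S,k)}$ are coupled over $M$ for all large $k$.
\end{proposition}

\begin{proof}
For each vertex $v$ of $Y$, take an atomless space $X_v$ whose measure is the reciprocal of the Haar measure of the stabilizer of $\tilde v$. The condition on the modular function gives $i(e)\mu(X_{\oo e})=\delta(\ell(e))\,i(\bar e)\mu(X_{\ta e})$. Thus we obtain a cover of $Y$ by choosing, for each pair $\{e,\bar e\}$, any bijection
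\[
X_{\oo e}\times\{1,\dots,i(e)\}\longrightarrow X_{\ta e}\times\{1,\dots,i(\bar e)\}
\]
that divides measure by $\delta(\ell(e))$.

We prescribe a small part of these bijections. One period of the axis of the hyperbolic element projects to a closed path $e_1\cdots e_r$ of label $1$. Choose small disjoint sets $Z_j\subseteq X_{\ta e_j}$, for $j\in\Z/r\Z$, with $\mu(Z_{j-1})=\delta(\ell(e_j))\mu(Z_j)$. Join $Z_{j-1}$ bijectively to $Z_j$ by edges above $e_j$, in such a way that the composite $u:Z_0\to Z_0$ is ergodic. There is room for these edges, since $e_{j+1}=\bar e_j$ can occur along a geodesic only if $i(\bar e_j)\geq2$. Complete the bijections arbitrarily, and restrict to the saturation of $Z_0$.

Collapse onto $Z_0$ along a forest containing the prescribed edges from $Z_{j-1}$ to $Z_j$ for $1\leq j<r$. The result consists of the edges of $u$, labelled $1$, and a set $E$ of other edges. The set $E$ is not null, for otherwise the pmp $G_Y$-space of Lemma \ref{lem:cover} would be amenable, and so would $G_Y$ \cite[\S4.3]{Zim}. If $\delta|_\Delta\equiv1$, then $|E|<\infty$.

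Let $\Delta_0$ be generated by the labels that occur on non-null parts of $E$. The map $(g,x)\mapsto\rho_Y(g)\Delta_0$, for $x\in Z_0$, descends to an equivariant map from this pmp space to $\Delta/\Delta_0$. So $\Delta_0$ has finite index, and it is generated by finitely many of these labels, say $s_1,\dots,s_m$. The modular function takes rational values; write $\delta(s_i)=q_i/p_i$ in lowest terms, and let $S$ be the list of the $(q_i,p_i,s_i)$.

For small $\varepsilon$, choose $X\subseteq Z_0$ of measure $\varepsilon$, and sets $E_i\subseteq E$ of edges labelled $s_i$ with $|E_i|=q_i\varepsilon$. Collapse onto $X$ along $u$. This replaces $u$ by its first return map $u_X$, which is ergodic. By (H1), we can slide $E_i$ along $u_X$ until it has out-degree $q_i$ and in-degree $p_i$. Now $u_X$ and the $E_i$ cover $Y(S)$ and satisfy (i)--(iii) of Lemma \ref{lem:slide}. If $\delta|_\Delta\equiv1$, we take $\varepsilon=|E|/(k+m)$, so that the remaining edges have mass $k\varepsilon$. Hence $\G|_X$ is also the path groupoid of a cover of $Y(S,k)$. Apply Lemmas \ref{lem:cover} and \ref{lem:models}, with $\Psi=1$.
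\end{proof}

\subsection{Coupling two roses}

\begin{proposition}\label{prop:tworoses}
Let the labels of $S$ and $S'$ generate groups $\Delta$ and $\Delta'$ whose closures $L,L'$ are coupled in $M$. Then $G_{Y(S,k)}$ and $G_{Y(S',k')}$ are coupled over $M$ for some pairs $(k,k')$ with both entries arbitrarily large.
\end{proposition}

\begin{proof}
Let $m$ be an ergodic measure on $M$ as in the definition. Give $W=M\times\R$ the measure $\mu=m\times\mathrm{Leb}$, and let $\Psi:W\to M$ be the projection. Let $(s,s')\in\Delta\times\Delta'$ act by
\[
(z,t)\longmapsto(s^{-1}zs',ct),
\]
where $c=c(s,s',z)>0$ is chosen so that $\mu$ is divided by $\delta(s)$. The measure $\mu'=\delta(\Psi)^{-1}\mu$ is then divided by $\delta(s')$. Let $\Q$ translate the coordinate $t$, with label $(1,1)$. Every edge below will be given by a composite of these maps. It therefore has two labels $(s,s')$, it satisfies $s\Psi(\ta e)=\Psi(\oo e)s'$, and \eqref{eq:mass} holds for $\mu$ with the first label and for $\mu'$ with the second.

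The relation $R$ generated by $\Delta'$ and $\Q$ preserves $\mu$. Since $\Delta'$ is dense in $L'$, its invariant sets are those pulled back from $M/L'$. Choose $X=\{(z,t):0<t<f(z)\}$, with $f>0$, such that $\mu|_X$ projects to the invariant probability measure on $M/L'$. For $(q,p,s)\in S$, (H1) shows that $q$ copies of the image of $X$ under $(s,1)$ are $R$-equivalent to $p$ copies of $X$. This gives edges on $X$ with first label $s$, out-degree $q$ and in-degree $p$. Add the edges of a transformation in the full group of $R|_X$ that has the same invariant sets as $R|_X$; such a transformation exists by \cite[Theorem 3.5]{Kec10}, applied on each ergodic component. For the first labels, these rails cover $Y(S)$. They are ergodic because $\Delta$ is ergodic on $M/L'$.

Symmetrically, construct a set $X'$ and rails on it that cover $Y(S')$ for $\mu'$ and the second labels. On $X\sqcup X'$, join each point of $X$ to one point of $X'$, and each point of $X'$ to one point of $X$, by rational translations. Also attach $d$ loops labelled $(1,1)$ to each point of $X$. Let $\G$ be the path groupoid of the whole graph.

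If $\delta$ is trivial on $L$, it descends to $L\backslash M$, so recurrence makes it trivial on $L'$; the converse is symmetric. In this case $\delta$ is $m$-almost everywhere constant, and we stretch $X'$ in the coordinate $t$ beforehand so that $\mu(X')=\mu(X)=1$. Each of our families of edges then has integer mass.

Collapse $X'$ onto $X$ along the connecting edges that leave $X'$. Paths of first label $1$ preserve the coset $\Psi L'$, so Lemma \ref{lem:slide} applies. It shows that $\G|_X$, with the first labels, comes from a cover of $Y(S,k)$. Likewise $\G|_{X'}$, with the second labels, comes from a cover of $Y(S',k')$. Here $k,k'$ are either arbitrary or at least $d$. Extend the two cocycles of Lemma \ref{lem:cover} to $\G$ by making each trivial on the edges collapsed to obtain it, and apply Lemma \ref{lem:models}.
\end{proof}

\section{Linearizing equivariant cocycles}\label{sec:linear}

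Fix a measure preserving coupling $\Omega$ of $\Gamma$ and $\Lambda$, written as a left action of $\Theta=\Gamma\times\Lambda$. In this section $A$ is any $\Gamma$-module and $B$ is any $\Lambda$-module. We view both as $\Theta$-modules.

A \textbf{fibered action} is a measurable field $X=(X_w)_{w\in\Omega}$ of pmp $A$-spaces, together with an action of $\Theta$ by measure preserving maps $X_w\to X_{\theta w}$ such that $\theta(ax)=(\theta a)(\theta x)$. Probabilities on $X$ refer to any probability measure in the class of $\Omega$. If $W\subseteq\Omega$ is a fundamental domain for $\Gamma$, then $\Lambda$ acts pmp on $W$ and on $X|_W$: an element $\lambda$ acts at $w$ by the unique $\theta=(\gamma,\lambda)$ with $\theta w\in W$. In the same way, $\Gamma$ acts over any fundamental domain $W'$ for $\Lambda$.

A cocycle $c:A\times X\to B$ is \textbf{linear} if $c(a,x)=D(x)a$ for an $A$-invariant map $D:X\to\Hom(A,B)$. It is \textbf{equivariant} if for each $\theta$ there is a map $t_\theta:X\to B$ with
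\begin{equation}\label{eq:equiv}
c(\theta a,\theta x)=\theta c(a,x)+t_\theta(ax)-t_\theta(x).
\end{equation}
It is \textbf{admissible} if this holds up to a linear cocycle depending on $\theta$.

\begin{theorem}[Linearization]\label{thm:linear}
Suppose that $A$ has no nonzero amenable quotient, or that $B$ has no nonzero amenable submodule. Then every admissible cocycle of every fibered action is cohomologous to a linear cocycle.
\end{theorem}

\subsection{Tightness}
A cocycle is \textbf{tight} if the laws of $c(a,\cdot)$, $a\in A$, form a tight family. The tight cocycles are exactly the coboundaries \cite{MS}. Indeed, F{\o}lner averaging of the zero section gives an invariant probability measure on the skew product $X\times B$, and its fiberwise coordinatewise medians provide a transfer function. In particular, a linear coboundary is zero.

Let $Z$ be the relatively independent square of $X$ over its $A$-invariant sets, with the diagonal action. For $z=(x,x')$ put
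\[
\tilde c(a,z)=c(a,x)-c(a,x').
\]
If $c$ is admissible, then $\tilde c$ is equivariant. For $\Z$-actions, the next lemma is essentially in \cite{AW}.

\begin{lemma}\label{lem:symm}
If $\tilde c$ is tight, then $c$ is cohomologous to a linear cocycle.
\end{lemma}

\begin{proof}
Being a coboundary, $\tilde c$ is tight over almost every ergodic component of $X$. On such a component let $m(a)$ be the coordinatewise median of $c(a,\cdot)$. The variables $c(a,\cdot)-m(a)$ are tight, so the cocycle identity bounds $m(a+a')-m(a)-m(a')$. Hence $Da=\lim_n m(na)/n$ is additive and at bounded distance from $m$. It is measurable, so it is linear. Thus $c-D$ is tight on almost every component, and therefore on $X$.
\end{proof}

For sequences of random variables, $U_k=o(V_k)$ will mean that $|U_k|/V_k\to0$ in probability. Given a cocycle $c$, sequences $K_k,r_k\to\infty$, and a scale $R\geq r_k$, define the rescaled map
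\begin{equation}\label{eq:rescale}
f_k(a)=c(Ra,x)/K_k .
\end{equation}
Unless a value of $R$ has been selected, $\log R$ is independent of everything else and uniform in $[\log r_k,\log r_k+k]$. We will repeatedly use two facts. Multiplying $R$ by a constant changes its law by $o(1)$ in norm. Also, the terms $t_\theta$ in \eqref{eq:equiv} become $o(1)$ after division by $K_k$, since $A$ preserves the fiber measures.

\begin{lemma}\label{lem:criterion}
Let $p\in A$ be an independent Gaussian vector. Suppose that for all $K_k,r_k\to\infty$ there are scales $R=R_k\geq r_k$ for which $f_k(p)=o(1)$ along a subsequence. Then $c$ is tight.
\end{lemma}

\begin{proof}
Otherwise there are $a_k\in A$ and $K_k\to\infty$ such that $|c(a_k,\cdot)|>K_k$ with probability bounded below. Take $r_k\geq|a_k|$ and write
\[
c(a_k,x)=c\bigl(R_k(p+a_k/R_k),x\bigr)-c(R_kp,a_kx).
\]
The laws of $p+a_k/R_k$ are uniformly absolutely continuous with respect to that of $p$. So both terms are $o(K_k)$ along the subsequence, a contradiction.
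\end{proof}

\subsection{The conformal cases}

\begin{lemma}\label{lem:easy}
An equivariant cocycle is tight in each of the following cases:
\begin{enumerate}[(a)]
\item $A$ is conformal and $B$ has no nonzero amenable submodule;
\item $B$ is conformal and $A$ has no nonzero amenable quotient.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $p$ be a standard Gaussian for the conformal structure. The law of $Rp$ is asymptotically invariant in norm under every similarity. Work over a fundamental domain $W$ for $\Gamma$, and let $\bar B$ be the compactification of $B$ by its sphere at infinity. By \eqref{eq:equiv}, every limit of the laws of $f_k(p)$ on $\bar B$ is $\Lambda$-invariant. By Lemma \ref{lem:furst} it is the point mass at $0$. As $W$ is arbitrary, $f_k(p)=o(1)$, and Lemma \ref{lem:criterion} applies.

(b) Work over a fundamental domain $W'$ for $\Lambda$. Give $X|_{W'}\times B\times\RR$ the measure $dx\,dv\,dr/r^{1+\dim B}$. Let $a\in A$ and the generators of $\Gamma$ act by
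\[
(x,v,r)\mapsto(ax,v+c(a,x),r),\qquad (x,v,r)\mapsto(\theta x,\theta v+t_\theta(x),\|\theta\|_B\,r).
\]
These maps preserve the measure, and by \eqref{eq:equiv} they satisfy the relation in Lemma \ref{lem:gap}. The normalized indicators $\chi_k$ of the sets $\{|v|\leq r,\ e^k\leq r\leq e^{2k}\}$ are asymptotically invariant under the generators. Hence $\inf_a\langle a\chi_k,\chi_k\rangle\to1$. But $\langle a\chi_k,\chi_k\rangle$ is at most the probability that $|c(a,\cdot)|\leq2e^{2k}$. So $c$ is tight over every $W'$, and hence tight.
\end{proof}

\subsection{Approximately additive maps}
Let $\nu$ be a symmetric probability measure on the unit sphere of $A$ that is not carried by a hyperplane. A \textbf{sample} is a vector $su$, where $u$ has law $\nu$ and $s$ is an independent exponential variable. The law of a sample may be singular.

\begin{lemma}\label{lem:cauchy}
Let $f_k:A\to B$ be Borel maps such that, for every $m$ and independent samples $a_1,\dots,a_m$,
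\begin{equation}\label{eq:additive}
f_k(a_1+\dots+a_m)=\sum_i f_k(a_i)+o\Bigl(1+\sum_i|f_k(a_i)|\Bigr).
\end{equation}
Then there are linear maps $D_k$ such that $(f_k-D_k)/(1+\|D_k\|)\to0$ locally in Lebesgue measure.
\end{lemma}

\begin{proof}
Estimates in probability persist under a fixed absolutely continuous change of law. Let $n=\dim A$, and let $p=a_1+\dots+a_n$, where the samples are conditioned to form a basis. The law of $p$ is absolutely continuous. Let $N_k$ be the least number such that
\[
1+|f_k(p)|+\textstyle\sum_i|f_k(a_i)|\leq N_k
\]
with probability at least $0.9$. Choose $\eta>0$ such that translating $p$ by a vector of norm at most $\eta$ changes the probability of any event by at most $0.1$. Call such vectors small.

For each small $a$, with probability at least $0.7$ both the displayed inequality and $|f_k(p+a)|\leq N_k$ hold. By \eqref{eq:additive} with $m=n+1$, a sample conditioned to be small therefore satisfies $|f_k(a)|\leq3N_k$ with probability tending to $1$. The law of a sum of $n$ small samples dominates Lebesgue measure, in the sense of absolute continuity, near $0$. Longer sums do so on any given ball. Hence $\varphi_k=f_k/N_k$ is locally bounded in measure, and
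\begin{equation}\label{eq:cauchy}
\varphi_k(v+v')-\varphi_k(v)-\varphi_k(v')\to0
\end{equation}
locally in measure on $A^2$.

Fix an integer $l$. Summing \eqref{eq:cauchy} along $v',v'+v,\dots,v'+lv$ gives $\varphi_k(lv)-l\varphi_k(v)\to0$ locally in measure. So, for large $l$ and then large $k$, the map $\varphi_k$ is close to $0$ on most of the ball of radius $1/l$. By \eqref{eq:cauchy}, the truncations of $\varphi_k$ are then close in $L^1_{\mathrm{loc}}$ to their averages over balls of that radius, which are equicontinuous. Thus $(\varphi_k)$ is relatively compact for local convergence in measure. Its limit points are measurable and almost everywhere additive, hence almost everywhere linear. So $\varphi_k-E_k\to0$ for a bounded sequence of linear maps $E_k$. Put $D_k=N_kE_k$.

It remains to bound $N_k$. Let $a$ be any sample, and let $v$ be an independent sum of $n$ small samples forming a basis. Both $v$ and $a+v$ have absolutely continuous laws, so \eqref{eq:additive} gives $\varphi_k(a)=E_ka+o(1+|\varphi_k(a)|)$. Hence $f_k(a)=D_ka+o(N_k)$. The minimality of $N_k$ now yields $N_k\leq1+K\|D_k\|+o(N_k)$ for a constant $K$, as required.
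\end{proof}

\subsection{The irreducible case}

\begin{proposition}\label{prop:irreducible}
If $A$ and $B$ are irreducible and nonconformal, and $c$ is admissible, then $\tilde c$ is tight.
\end{proposition}

\begin{proof}
Fix $K_k,r_k\to\infty$, and define $f_k(a)=\tilde c(Ra,z)/K_k$ as in \eqref{eq:rescale}. We verify the hypothesis of Lemma \ref{lem:criterion}, passing to subsequences freely.

\smallskip\noindent\emph{Step 1: choosing directions.}
Let $W$ be a fundamental domain for $\Gamma$, with normalized measure $dw$. Identify the unit sphere $S(A)$ with the space of rays, so that $\Lambda$ acts on $W\times S(A)$. We claim that the walk of Theorem \ref{thm:walk} has a stationary measure $\nu=\int\delta_w\otimes\nu_w\,dw$ there, with each $\nu_w$ symmetric and not carried by a hyperplane.

Let $d\geq1$ be least such that the Grassmannian $\Gr_d(A)$ has a $\Gamma$-invariant probability measure $\kappa$. Then $\Lambda$ acts pmp on $W\times\Gr_d(A)$. By compactness, the bundle with fiber $S(U)$ over $(w,U)$ has a stationary measure above $dw\,d\kappa$, with symmetric fiber measures $\nu_{w,U}$. Let $V(w,U)\subseteq U$ be the span of the support of $\nu_{w,U}$. By stationarity, each generator maps $V$ at a point into $V$ at the image point. These inclusions are equalities, since the base measure is invariant.

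Thus $V$ extends to a $\Theta$-equivariant map on $\Omega\times\Gr_d(A)$, which is the same as a $\Gamma$-equivariant map on the pmp space $(\Lambda\backslash\Omega)\times\Gr_d(A)$. Its law there is $\Gamma$-invariant, so $V(w,U)=U$ by the choice of $d$. Put $\nu_w=\int\nu_{w,U}\,d\kappa(U)$. Its support spans $A$, because $A$ is irreducible.

\smallskip\noindent\emph{Step 2: images of these directions.}
Let $\nu_\xi=\lim\xi_1\cdots\xi_n\nu$ be the martingale limits. They lie above $dw$, average to $\nu$, and satisfy $\nu_\xi=\xi_1\nu_{\xi^+}$. Choose $\xi$, then $(w,u)$ with law $\nu_\xi$, then $z\in Z_w$, and put $a=su$ with $s$ exponential. Given $w$, the vector $a$ is a sample for $\nu_w$, and $\xi$ has its original law. We claim that
\begin{equation}\label{eq:direction}
\dist(f_k(a),h(\xi))=o(1+|f_k(a)|).
\end{equation}

Let $P_{k,\xi}$ be the conditional law of $(w,Ra,z)$. The measures $P_{k,\xi}$ and $\xi_1P_{k,\xi^+}$ differ only by a radial factor that is independent of $k$ and $R$. Their distance in norm therefore tends to $0$. By \eqref{eq:equiv}, any limit of the joint law of $\xi$ and $f_k(a)\in\bar B$ has conditional measures with $\kappa_\xi=\xi_1\kappa_{\xi^+}$. The mass of $\bar B\smallsetminus\{0\}$ is shift invariant, hence constant. Projecting this part to $\PP(B)$ and using Theorem \ref{thm:walk}(a), we find that $\kappa_\xi$ is carried by the closure of $h(\xi)$. This proves \eqref{eq:direction}.

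\smallskip\noindent\emph{Step 3: parallelograms.}
Given $w$, take independent copies $(\xi,a)$ and $(\xi',a')$, and a vector $v$, all jointly independent of $z$. Consider the images of the four sides of a parallelogram:
\begin{align*}
b_0&=f_k(v+a)-f_k(v),& b_1&=f_k(v+a'+a)-f_k(v+a'),\\
b_0'&=f_k(v+a')-f_k(v),& b_1'&=f_k(v+a+a')-f_k(v+a).
\end{align*}
Since $A$ preserves the measure on $Z_w$, estimate \eqref{eq:direction} holds for $b_0,b_1$ with $h(\xi)$, and for $b_0',b_1'$ with $h(\xi')$. By Theorem \ref{thm:walk}(b), these subspaces make a positive angle, whose law does not depend on $k$. The vector $e=b_1-b_0=b_1'-b_0'$ is close to both subspaces. Hence $e=o(1+|b_0|+|b_0'|+|e|)$, that is,
\[
e=o(1+|b_0|+|b_0'|).
\]
Now take samples $a_1,\dots,a_m$, independent given $w$. By induction on the size of a set $I$ not containing $i$, the increment of $f_k$ along $a_i$ from the point $\sum_{j\in I}a_j$ equals $f_k(a_i)+o(1+\sum_j|f_k(a_j)|)$. Summing increments gives \eqref{eq:additive}, in probability over all the variables.

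By Fubini's theorem we can select deterministic scales $R_k\geq r_k$, and a subsequence, such that the hypothesis of Lemma \ref{lem:cauchy} holds for almost every $z\in Z|_W$. From now on $p$ is an independent Gaussian vector. For every $z\in Z$, choose measurably a map $D_k(z)\in E=\Hom(A,B)$ that minimizes, to within $1/k$, the mean over $p$ of $\min\{1,|f_k(p)-Dp|/(1+\|D\|)\}$. Then
\begin{equation}\label{eq:slope}
f_k(p)=D_k(z)p+o(1+\|D_k(z)\|)
\end{equation}
over $W$. By \eqref{eq:equiv}, $\theta D_k(z)\theta^{-1}$ is an approximation of the same kind at $\theta z$. So \eqref{eq:slope} holds on all of $Z$. Moreover, any two such approximations differ by $o(1+\|D_k\|)$. Let $F_k(z)$ be the unit vector in $E\oplus\R$ in the direction of $(D_k(z),1)$. For the action of $\Theta$ on rays, we obtain
\begin{equation}\label{eq:Fequiv}
F_k(\theta z)=\theta F_k(z)+o(1).
\end{equation}

\smallskip\noindent\emph{Step 4: the slope is asymptotically $A$-invariant.}
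Work now over a fundamental domain $W'$ for $\Lambda$. Let $z_1,z_2,\dots\in Z|_{W'}$ be conditionally independent points of the same $A$-ergodic component. Along a subsequence, $(w,F_k(z_1),F_k(z_2),\dots)$ converges in law to some $(w,U_1,U_2,\dots)$. The $U_i$ are exchangeable, and by \eqref{eq:Fequiv} the limit law is $\Gamma$-invariant.

Let $\Phi$ be a bounded Borel function of $m$ rays that is invariant under $\GL(E\oplus\R)$. We claim that
\begin{equation}\label{eq:config}
\Phi(U_1,\dots,U_m)=\Phi(U_{m+1},\dots,U_{2m})\quad\text{almost surely.}
\end{equation}
Choose a continuous $\Phi'$ within $\varepsilon$ of $\Phi$ in $L^2$ of the limit law. As $k\to\infty$, each generator of $\Gamma$ moves the function $\Phi'(F_k(z_1),\dots,F_k(z_m))$ by at most $2\varepsilon+o(1)$ in $L^2$. Let $A^m$ act on $(z_1,\dots,z_m)$ coordinatewise. Its invariant functions depend only on the common ergodic component. By Lemma \ref{lem:gap} for the module $A^m$, our function is within $2K\varepsilon+o(1)$ of such a function. Letting $k\to\infty$ and then $\varepsilon\to0$ proves \eqref{eq:config}. By exchangeability, $\Phi$ almost surely takes a single value on all $m$-tuples of the $U_i$ with distinct indices.

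This forces $U_1=U_2$. Indeed, let $m\geq2$ be the least size of a linearly dependent subfamily. Then any $m$ of the $U_i$ satisfy a linear relation, unique up to scale, with nonzero coefficients. The product of two of its coefficients has a sign that is independent of all choices. If this sign were positive, $U_m$ and $U_{m+1}$ would both be negative combinations of $U_1,\dots,U_{m-1}$. Eliminating $U_1$ would give a relation among $U_2,\dots,U_{m+1}$ with two coefficients of opposite signs. So the sign is negative. This is possible only if $m=2$ and $U_1=U_2$.

Consequently $F_k=F_k'+o(1)$, where $F_k'$ is the conditional expectation of $F_k$ on the $A$-invariant sets of $Z$.

\smallskip\noindent\emph{Step 5: the slope vanishes.}
Here we use that $\tilde c$ is a difference. Fix $\lambda\in B^*$ and $\varepsilon>0$. Write $F_k'p$ for the $E$-component of $F_k'$ applied to $p$, and let
\[
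S_k=\{(x,x',p):\lambda(F_k'(x,x')p)>\varepsilon\},\qquad \tau_k(x,p)=\lambda(c(R_kp,x)).
\]
By \eqref{eq:slope} and Step 4, the part of $S_k$ where $\tau_k(x,p)\leq\tau_k(x',p)$ has measure $o(1)$. The conditional probability $s_k$ of $S_k$ given $(x,p)$ is $A$-invariant in $x$, so it depends only on $p$ and on the ergodic component of $x$.

Fix these two data. With probability at least $s_k/2$, the point $x$ is such that $\{x':\tau_k(x',p)<\tau_k(x,p)\}$ has measure at most $s_k/2$. So the part of $S_k$ just mentioned has conditional measure at least $s_k^2/4$. It follows that $s_k=o(1)$. As $\lambda$ and $\varepsilon$ are arbitrary, the $E$-component of $F_k$ is $o(1)$. Thus $D_k=o(1)$ over $W'$, and by \eqref{eq:Fequiv} over all of $\Omega$. By \eqref{eq:slope}, $f_k(p)=o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:linear}}
Say that $(A,B)$ is \emph{good} if the conclusion holds for all fibered actions. We first show that goodness is closed under extensions in either variable.

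Suppose that $(A,B')$ and $(A,B/B')$ are good. After subtracting a coboundary and a linear cocycle, an admissible $c$ takes values in $B'$. Applying a linear projection onto $B'$ to \eqref{eq:equiv} shows that it is admissible as a $B'$-valued cocycle. So $(A,B)$ is good.

Suppose that $(A',B)$ and $(A/A',B)$ are good. After subtracting a coboundary, $c(a',x)=D(x)a'$ for $a'\in A'$, with $D$ invariant under $A'$. For $a\in A$, commutativity gives
\begin{equation}\label{eq:commute}
(D(ax)-D(x))a'=c(a,a'x)-c(a,x).
\end{equation}
As a cocycle of $A'$, the left side is linear and the right side is a coboundary. So both vanish. Thus $D$ is $A$-invariant and $c(a,\cdot)$ is $A'$-invariant. After subtracting a linear extension of $D$, the cocycle descends to the action of $A/A'$ on the space of $A'$-ergodic components. Restricting the admissibility identity to $A'$ shows in the same way that $t_\theta$ and the linear term descend too. So $(A,B)$ is good.

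By Lemma \ref{lem:symm}, the pairs in Lemma \ref{lem:easy} and Proposition \ref{prop:irreducible} are good. A composition series of $A$ then shows that $(A,B)$ is good for every $A$ when $B$ is irreducible and nonconformal. With Lemma \ref{lem:easy}(b), a composition series of $B$ shows that $(A,B)$ is good for every $B$ when $A$ has no nonzero amenable quotient. This applies to $A_\rig$. Finally, if $B$ has no nonzero amenable submodule, Lemma \ref{lem:easy}(a) handles the composition factors of $A/A_\rig$. \qed

\section{Proofs of Theorems \ref{thm:haagerup}, \ref{thm:rigid} and \ref{thm:main}}\label{sec:proof}

Again $A$ and $B$ denote the holonomy modules. We put $M=\Aut(j_A)\times\RR$ and let $\delta$ be its last coordinate.

\subsection{Sufficiency in Theorem \ref{thm:main}}
Assume (1)--(3). By (1) and (3), the space $A^\circ$ and the group $M^\circ$ are the same for $\Gamma$ and $\Lambda$. By Proposition \ref{prop:reduce}(b), it suffices to show that $G^\circ$ and $H^\circ$ are measure equivalent.

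If neither group is folded, Lemma \ref{lem:folded} identifies $G$ and $H$ with $L_\Gamma$ and $L_\Lambda$. Then $M$, with the measure given by (3), is a coupling over $M$, and Proposition \ref{prop:reduce}(a) applies.

If both are folded, label their quotient graphs by the reduced holonomies. By Lemmas \ref{lem:closures} and \ref{lem:folded} and Propositions \ref{prop:rose} and \ref{prop:tworoses}, there is a sequence
\[
G,\quad G_{Y(S,k)},\quad G_{Y(S',k')},\quad H
\]
in which consecutive groups are coupled over $M$. Each of them maps into $L_\Gamma$ or $L_\Lambda$, so the kernel and cokernel of $j_A$ are amenable modules for each. Apply Proposition \ref{prop:reduce}(a) three times. \qed

\subsection{Necessity in Theorem \ref{thm:main}}
Suppose that $\Gamma$ and $\Lambda$ are measure equivalent. Inducing from these lattices gives a measure preserving coupling $\Omega$ of $\tilde G=G\ltimes A$ and $\tilde H=H\ltimes B$. It is also a coupling of $\Gamma$ and $\Lambda$. We write all actions on the left. The following lemma is proved by an argument of Adams \cite{Ada}; compare \cite{Kid}.

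\begin{lemma}\label{lem:vertex}
There is an $A$-invariant, $\tilde H$-equivariant map from $\Omega$ to the vertex set of $T'$.
\end{lemma}

\begin{proof}
Call a map \emph{natural} if it is $A$-invariant and $\tilde H$-equivariant. The largest $A\times\tilde H$-invariant set carrying a natural map to vertices is $\tilde G$-invariant, as $A$ is normal. Suppose that its complement $\Omega_1$ is not null.

Since $A$ is amenable, there are natural maps from $\Omega_1$ to probability measures on $\partial T'$. Their values are supported on at most two points. Indeed, otherwise the median of three distinct random ends gives a probability measure on vertices. Its heaviest atoms have a central vertex or edge, and an $H$-invariant orientation then selects a vertex.

Natural maps can be averaged, so one of them has the largest support. By normality of $A$, this support is a $\tilde G$-invariant function of $w$. Pushing forward the finite invariant measure on $\tilde G\backslash\Omega_1$, we get an $H$-invariant probability measure on $\partial T'$. Then $H$ is amenable, and so is $\Lambda$, a contradiction.
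\end{proof}

The fibers of this map are $A\times B$-invariant. They have finite covolume for $B$, because $B$ is cocompact in the open vertex stabilizers of $\tilde H$. Thus the covolume $m_B$ is a $\sigma$-finite measure on the $A\times B$-invariant subsets of $\Omega$. By symmetry, so is $m_A$. For $\theta=(\gamma,\lambda)$ and an invariant set $I$, we have $m_A(\theta I)=m_A(I)/|\det\rho(\gamma)|$, and likewise for $m_B$. So the density $r=dm_B/dm_A$ satisfies
\begin{equation}\label{eq:det}
r(\theta w)=|\det\rho(\gamma)|\;r(w)\;|\det\rho'(\lambda)|^{-1}.
\end{equation}

\subsubsection*{The linear maps}
Choose $p:\Omega\to B$ with $p(bw)=p(w)+b$. Then $c(a,w)=p(aw)-p(w)$ is a cocycle of the action of $A$ on $B\backslash\Omega$. Let $X_w$ be the ergodic component of the image of $w$. By the previous paragraph it carries an invariant probability measure. These spaces form a fibered action, and $c$ is equivariant, with $t_\theta=p\circ\theta-\theta p$.

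Apply Theorem \ref{thm:linear} to $(A_\rig,B)$ and to $(A,B/B_\am)$. We obtain linear maps
\[
D(w):A_\rig\to B,\qquad \bar D(w):A\to B/B_\am
\]
to which the corresponding restriction and reduction of $c$ are cohomologous on $X_w$. The first is constant on $X_w$ by \eqref{eq:commute}. Since linear coboundaries vanish, these maps are unique. Hence they are $A\times B$-invariant and $\Theta$-equivariant, and they induce the same map $A_\rig\to B/B_\am$.

Lemma \ref{lem:easy}(b), applied down a composition series of $B/B_\rig$, shows that $D$ takes values in $B_\rig$. Lemma \ref{lem:easy}(a), applied up a composition series of $A_\am$, shows that $\bar D$ vanishes on $A_\am$. So $(D,\bar D)$ intertwines $j_A$ with $j_B$. Symmetrically, we obtain $(D',\bar D')$, which intertwines $j_B$ with $j_A$.

Tightness on almost every component makes the two differences coboundaries on $B\backslash\Omega$. Correcting $p$ by the transfer functions, we get maps $p:\Omega\to B$ and $q:\Omega\to B/B_\am$ with
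\begin{align*}
p((a,b)w)&=p(w)+D(w)a+b &&(a\in A_\rig,\ b\in B),\\
q((a,b)w)&=q(w)+\bar D(w)a+b &&(a\in A,\ b\in B).
\end{align*}
Let $p':\Omega\to A$ and $q':\Omega\to A/A_\am$ be their counterparts.

For $a\in A_\rig$, the flow $w\mapsto(ta,-tD(w)a)w$ preserves the measure, the map $p$, and the fibers from Lemma \ref{lem:vertex}. So $\Omega$ is exhausted by flow-invariant sets of finite measure. Along the flow, $p'$ changes by $t(a-D'Da)$, and recurrence gives $D'D=1$. Similarly, $q'-\bar D'q$ is a function on $B\backslash\Omega$ that changes by $a-\bar D'\bar Da$ under $a\in A$. Recurrence gives $\bar D'\bar D=1$ on $A/A_\am$. By symmetry, $(D',\bar D')$ is an isomorphism from $j_B$ to $j_A$.

\subsubsection*{Condition (3)}
Identify $j_B$ with $j_A$. By equivariance and \eqref{eq:det}, the map $\Psi=(D',\bar D',r)$ couples $\Gamma$ and $\Lambda$ over $M$. Now use Lemma \ref{lem:closures}.

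\subsubsection*{Condition (1)}
Suppose that $A_\am\subseteq A_\rig$. Then $p$ modulo $B_\rig$ is $A_\am$-invariant. For almost every $v\in A/A_\am$, we can therefore define a map $\tilde p:A\backslash\Omega\to B/B_\rig$ by
\[
\tilde p(Aw)=p(aw)+B_\rig,\quad\text{where $a$ is chosen so that }q'(aw)=v.
\]
Since $q'$ is $B_\am$-invariant, $\tilde p(bAw)=\tilde p(Aw)+b$ for $b\in B_\am$. The action of $B$ on $A\backslash\Omega$ preserves an equivalent finite measure, so recurrence gives $B_\am\subseteq B_\rig$. The converse is symmetric.

\subsubsection*{Condition (2)}
Let $N\leq\Gamma$ and $N'\leq\Lambda$ be the kernels of the reduced holonomies, and suppose that $N$ is amenable. By Lemma \ref{lem:folded}, $\bar\rho(\Gamma)$ is discrete, so its left action on $M$ has a Borel transversal. The preimage $\Omega_0$ of this transversal under $\Psi$ is $N\times N'$-invariant, and $N\backslash\Omega_0\cong\Gamma\backslash\Omega$ has finite measure. The group $N'$ has a fundamental domain in $\Omega_0$, so its action groupoid on $N\backslash\Omega_0$ is stably isomorphic to that of $N$ on $N'\backslash\Omega_0$. It is therefore amenable. A group with an amenable pmp action is amenable \cite[\S4.3]{Zim}, so $\Lambda$ is not folded. The converse is symmetric. \qed

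\subsection{Proof of Theorem \ref{thm:haagerup}}
The amenable case follows from \cite{OW}. Otherwise $A_\rig=0$ and $A_\am=A$, so $M=\RR$ and $\bar\rho=|\det\rho|$. The kernel has abelian quotient, so the group is folded. Thus only (3) can distinguish two such groups. Any two nontrivial closed subgroups of $\RR$ are cocompact, hence coupled by the Haar class. The trivial subgroup is coupled only with itself. The groups $\mathbf F_2\times\Z$ and $\BS(2,3)$ realize the two cases. \qed

\subsection{Proof of Theorem \ref{thm:rigid}}
(a) Passing to a free subgroup of finite index in $\SL_2(\Z)$ gives a GBS group with an irreducible nonamenable module. So $n=\dim A_\rig$, which is an invariant by (3).

(b) If $F$ is commensurable with $gF'g^{-1}$ for a rational $g$, then $g\Z^2$ is commensurable with $\Z^2$. The semidirect products are then abstractly commensurable, hence measure equivalent.

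Conversely, suppose that they are measure equivalent. By (3), $F$ and $F'$ are coupled in $\GL_2(\R)$ by some measure $m$. Let $\partial F,\partial F'$ be their limit sets on the circle at infinity of the hyperbolic plane. By recurrence in $\GL_2(\R)/F'$, for $m$-almost every $g$ and every hyperbolic $\gamma\in F$, there are $n_i\to\infty$ and $h_i\in F'$ such that $\gamma^{n_i}gh_i$ stays bounded. So the repelling fixed point of $\gamma$ lies in $g\,\partial F'$. Such points are dense in $\partial F$. By symmetry, $\partial F=g\,\partial F'$ for almost every $g$.

If this set is the whole circle, then $F$ and $F'$, being finitely generated, are lattices. So both have finite index in $\SL_2(\Z)$. Otherwise its stabilizer in $\SL_2(\R)$ is a proper closed Zariski dense subgroup, hence discrete. Both $F$ and $gF'g^{-1}$ have finite index in this stabilizer, because their convex cores have finite positive area. So they are commensurable. Their intersection, and its conjugate inside $F'$, each span $\mathrm M_2(\Q)$ over $\Q$. Conjugation by $g$ thus preserves $\mathrm M_2(\Q)$, and $g$ is a multiple of a rational matrix by the Skolem--Noether theorem.

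Finally, let $a,b\in\SL_2(\Z)$ generate a Schottky group. The limit sets of the groups $\langle a^k,b^k\rangle$ have positive Hausdorff dimensions that tend to $0$. So these groups give infinitely many classes. \qed

\end{document}
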